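\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\def\supp{\mathop{\rm supp}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\Ran{\mathop{\rm Ran}\nolimits}
\def\adj{\mathop{\rm adj}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\cL{\mathcal{L}}
\def\cF{\mathcal{F}}
\def\cQ{\mathcal{Q}}
\def\HS{{\rm HS}}

\begin{document}
\begin{center}
{\large\bf Anderson localization at all energies\\
for Poisson point interactions in the plane}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Schr\"odinger operator on $\R^2$ with random point
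interactions of Poisson--Anderson type has pure point spectrum on the whole
real line, with simple eigenvalues and exponentially decaying eigenfunctions.
The density of the points is arbitrary. The only condition on the distribution
of the coupling constants is that it dominates some positive multiple, however
small, of the Cauchy distribution.
\end{abstract}

\section{Introduction}
Let $\Gamma\subset\R^2$ be locally finite and let
$\alpha=(\alpha_y)_{y\in\Gamma}$ be real numbers. If $u$ and its Laplacian,
computed in $\R^2\setminus\Gamma$, are square integrable, then for each
$y\in\Gamma$
\begin{equation}\label{expansion}
u(x)=-\frac{q_y(u)}{2\pi}\log|x-y|+r_y(u)+o(1)\qquad(x\to y).
\end{equation}
We call $q_y(u)$ the \textit{charge} of $u$ at $y$. The Schr\"odinger operator
with point interactions $H_{\Gamma,\alpha}$ acts as $-\Delta$ on those $u$
which satisfy
\begin{equation}\label{bc}
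r_y(u)=\alpha_yq_y(u)
\end{equation}
at every $y\in\Gamma$. The normalization of $\alpha_y$ is that of
\cite{AGHH,KMN}. We study the following model of an amorphous medium.

\begin{assumption}\label{assumption_PA}
\begin{enumerate}
\item $\Gamma_\omega$ is a Poisson configuration in $\R^2$ of constant
intensity $\rho>0$.
\item Given $\Gamma_\omega$, the coupling constants $\alpha_{\omega,y}$ are
independent, with a common distribution $\nu$ on $\R$.
\end{enumerate}
\end{assumption}

Put $H_\omega=H_{\Gamma_\omega,\alpha_\omega}$. Because Poisson points come
arbitrarily close to each other, even the following basic facts are
nontrivial.

\begin{theorem}[Kaminaga--Mine--Nakano \cite{KMN}]\label{theorem_KMN}
If all components of some $R$-neighborhood of $\Gamma$ are bounded, then
$H_{\Gamma,\alpha}$ is self-adjoint for every $\alpha$. Under Assumption
\ref{assumption_PA}, almost surely this condition holds and
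$\sigma(H_\omega)=\R$.
\end{theorem}

Theorem \ref{theorem_KMN} leaves open the type of the spectrum. The scaling
theory of Abrahams--Anderson--Licciardello--Ramakrishnan \cite{AALR} predicts
that all states of such a planar system are localized, however dilute the
scatterers and however high the energy.

Let us recall the rigorous results. For point interactions on a lattice with
random coupling constants, localization near the bottom of the spectrum is due
to Boutet de Monvel--Grinshpun \cite{BG} and Hislop--Kirsch--Krishna
\cite{HKK1}; see also \cite{HKK2}. For scalar Poisson potentials,
Germinet--Hislop--Klein \cite{GHK} prove localization near the bottom of the
spectrum, and in a given interval when the density is large. For Poisson point
interactions in $\R^3$, the tail of the integrated density of states is found
in \cite{KMN2}. The closest work to ours is the recent preprint of OpenAI
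\cite{OAI}. It obtains pure point spectrum at every disorder for the Anderson
model on $\Z^2$ with uniformly distributed potential, and does not assert
exponential decay of the eigenfunctions.

We prove the prediction of \cite{AALR} for $H_\omega$ under the following
condition.

\begin{assumption}\label{assumption_nu}
There is $c>0$ such that $\nu(A)\geq c\int_A(1+\alpha^2)^{-1}d\alpha$ for
every Borel set $A\subset\R$.
\end{assumption}

The self-adjoint boundary conditions at one point form a circle, parametrized
by $(\alpha+i)/(\alpha-i)$, and the Cauchy distribution is the uniform
distribution on this circle. So Assumption \ref{assumption_nu} says that the
random boundary condition has a uniformly distributed component. It holds for
$(1-\epsilon)\nu_0+\epsilon\cdot\mbox{Cauchy}$, where $\epsilon>0$ and $\nu_0$
are arbitrary; for example, $\nu_0$ may be a point mass.

\begin{theorem}\label{theorem_main}
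Suppose Assumptions \ref{assumption_PA} and \ref{assumption_nu} hold. Then the
following statements hold almost surely.
\begin{enumerate}
\item $L^2(\R^2)$ has an orthonormal basis of eigenfunctions of $H_\omega$.
The eigenvalues are simple and dense in $\R$.
\item For every eigenfunction $u$ there are $C,m>0$ such that
$\|u\|_{L^2(B_1(x))}\leq Ce^{-m|x|}$ for all $x\in\R^2$.
\end{enumerate}
\end{theorem}
\noindent
There is no restriction on the energy, on $\rho$, or on the constant $c$.
Assumption \ref{assumption_nu} is used throughout the proof, and we do not
treat compactly supported $\nu$. We prove neither dynamical localization nor
an explicit bound on the localization length.

The idea is to regard a point with a Cauchy coupling constant as an absorbing
channel which has been closed by a mirror with a uniform random phase. If some
channels are left open, their transmission probabilities form an electrical
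network, and closing a channel lowers the expected Dirichlet energy. This
comparison (Lemma \ref{lemma_closing} (ii)) and the estimate in Lemma
\ref{lemma_weak} (ii) are taken from \cite{OAI}. So is the plan of sections
4.2 and 4.3: one combines a small first variation of the energy, a logarithmic
test function and the submean inequality, and then obtains a contraction by
means of absorbing barriers and resampling. We prove everything that we use
from this scheme.

The continuum model needs further ingredients. The local solution spaces are
infinite dimensional, and the absorbing points are sparse and lie among
scatterers with an arbitrary distribution. We show by a random sampling
inequality that they nevertheless form opaque walls. The walls reduce the
problem to one subadditive quantity, as in stochastic homogenization
\cite{DM}. Finally, the spectral averaging of Simon--Wolff \cite{SW} sees only
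the subspace generated by the Cauchy points, and we prove by a dimension count
that this is the whole space.

Section 2 introduces the scattering matrices, and section 3 constructs the
walls. In section 4 we prove that the Green function decays exponentially at
almost every energy. Theorem \ref{theorem_main} is proved in section 5. Two
fractional moment estimates are collected in the Appendix.

We use the following notation. $B_t(x)$ is the open disk,
$\Lambda_t(x)=x+(-t,t)^2$, and $\Lambda_t=\Lambda_t(0)$. The set $(A)_t$ is
the $t$-neighborhood of $A$ in the maximum norm $|\cdot|_\infty$. We write
$\|u\|_A=\|u\|_{L^2(A)}$, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm.
The domain of $H$ is $\mathcal D(H)$. Constants $C,c>0$ may change from line
to line and may depend on $\rho$, $\nu$ and the energy. For the Mecke formula
and other standard facts on Poisson processes we refer to \cite{LP}.

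\section{Scattering matrices}
\subsection{Local estimates}
For $E\in\R$ let $\cL=-\Delta-E$, computed away from the interaction points.
If $u,v,\cL u,\cL v$ are locally square integrable and $u$ or $v$ has compact
support, then the Green formula \cite[section 2]{KMN} reads
\begin{equation}\label{green}
\int(v\,\cL u-u\,\cL v)\,dx=\sum_y\bigl(r_y(u)q_y(v)-q_y(u)r_y(v)\bigr).
\end{equation}
Define the \textit{incoming} and \textit{outgoing amplitudes} by
$a_y=(r_y+iq_y)/2$ and $b_y=(r_y-iq_y)/2$. For compactly supported $u$,
(\ref{green}) gives
\begin{equation}\label{flux}
\Im\int\bar u\,\cL u\,dx=\sum_y\bigl(|a_y(u)|^2-|b_y(u)|^2\bigr).
\end{equation}
Condition (\ref{bc}) is equivalent to $a_y=z_yb_y$, where
$z_y=(\alpha_y+i)/(\alpha_y-i)$.

Let $0<t\leq1$. Interior elliptic estimates and scaling give
\begin{align}
|u(x)|+t|\nabla u(x)|&\leq Ct^{-1}\|u\|_{B_t(x)},\label{elliptic}\\
|q_y(u)|+|r_y(u)|&\leq Ct^{-2}\bigl(\|u\|_{B_t(y)}+\|\cL u\|_{B_t(y)}\bigr).
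\label{charge}
\end{align}
In (\ref{elliptic}) the disk contains no interaction point and $\cL u=0$
there. In (\ref{charge}) the only interaction point in the disk is $y$.

For a bounded open set $\Omega$ we define a \textit{cut-off along
$\partial\Omega$} as follows. Let $s\leq1$ be a lower bound for the mutual
distances of the points in $(\partial\Omega)_3$. Let $\chi_0$ be $1_\Omega$
mollified on the scale $1/4$. Take $\vartheta\in C_0^\infty(B_{1/4}(0))$ with
$0\leq\vartheta\leq1$ and $\vartheta=1$ on $B_{1/8}(0)$, and put
\[
\chi(x)=\chi_0(x)+\sum_y\bigl(\chi_0(y)-\chi_0(x)\bigr)\,
\vartheta\bigl((x-y)/s\bigr).
\]
Then $0\leq\chi\leq1$, and $\chi=1_\Omega$ outside $(\partial\Omega)_1$. The
function $\chi$ is constant near each interaction point, so multiplication by
$\chi$ preserves homogeneous boundary conditions. If $\cL u=0$ in
$(\partial\Omega)_2$, then (\ref{elliptic}) implies
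\begin{equation}\label{commutator}
\|\cL(\chi u)-\chi\cL u\|\leq Cs^{-C}\|u\|_{(\partial\Omega)_2}.
\end{equation}

\subsection{Boundary values of the resolvent}
By Assumption \ref{assumption_nu} we may write $\Gamma_\omega=Y\cup\Gamma'$,
where $Y$ and $\Gamma'$ are independent marked Poisson configurations, $Y$ has
intensity $\rho_1>0$, and the coupling constants on $Y$ are standard Cauchy
variables. Thus the $z_y$ $(y\in Y)$ are independent and uniform on the unit
circle. We call $\Gamma'$ the \textit{background}.

Write $H=H_\omega$. Let $H'$ be the operator with $Y$ deleted, and let $H^P$
be the operator with a finite set $P\subset Y$ deleted. They are self-adjoint
by Theorem \ref{theorem_KMN}. For an operator $T$ put
$\|T\|_R=\|1_{\Lambda_R}T1_{\Lambda_R}\|$.

\begin{lemma}\label{lemma_apriori}
The following holds for almost every $E\in\R$. Almost surely, the resolvents
of $H$, $H'$ and all $H^P$ at $E+i\zeta$ converge as $\zeta\downarrow0$ in
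every seminorm $\|\cdot\|_R$. Denoting the limits by $G$, $G'$ and $G^P$, we
have
\begin{equation}\label{apriori}
\EE\|G\|_R^{1/2}+\EE\|G'\|_R^{1/2}\leq CR^5\qquad(R\geq1).
\end{equation}
\end{lemma}
\begin{proof}
Put $R(\lambda)=(H-\lambda)^{-1}$ and $n=\#(\Gamma_\omega\cap\Lambda_3(x))$.
For $\phi$ in a subspace of codimension at most $n$, the function
$R(\pm i)\phi$ has no charge in $\Lambda_3(x)$. By elliptic regularity it is
then bounded by $C\|\phi\|$ on $\Lambda_1(x)$. Since $\|R(\pm i)\|\leq1$, we
obtain
\begin{equation}\label{HS}
\|1_{\Lambda_1(x)}R(\pm i)\|_\HS^2\leq C+n.
\end{equation}
Apply Lemma \ref{lemma_weak} (i) to the last term of
\[
R(\lambda)=R(i)+(\lambda-i)R(i)^2+(\lambda-i)^2R(i)R(\lambda)R(i).
\]
With the Fubini theorem, this gives the existence of the limit. It also shows
that the integral of $\EE\|1_{\Lambda_1}G1_{\Lambda_1(x)}\|^{1/2}$ over a
bounded energy interval is bounded uniformly in $x$. Hence
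\[
\sum_{x\in\Z^2}(1+|x|)^{-3}\,\EE\|1_{\Lambda_1}G1_{\Lambda_1(x)}\|^{1/2}<\infty
\]
for almost every $E$, and stationarity yields (\ref{apriori}). The other
operators are treated in the same way.
\end{proof}

\textit{Until the end of section 4 we fix an energy $E$ as in Lemma
\ref{lemma_apriori}.} For compactly supported $\phi\in L^2$, the function
$u=G\phi$ satisfies $\cL u=\phi$ and (\ref{bc}). For compactly supported
$v\in\mathcal D(H)$ we have $G\cL v=v$, because
$R(E+i\zeta)\cL v=v+i\zeta R(E+i\zeta)v$. Also, $G$ equals its transpose. The
same statements hold for $G'$ and $G^P$.

\begin{definition}
A family of random variables $X_L\geq0$ is \textit{negligible} if
$\PP(X_L>L^{-p})=O(L^{-p})$ for every $p$. It is \textit{tempered} if for
every $p$ there is $C$ with $\PP(X_L>L^C)=O(L^{-p})$.
\end{definition}

These estimates are always understood to be uniform in the deterministic
parameters. The product of a tempered and a negligible variable is negligible,
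and so is a sum of polynomially many negligible variables. The number of
points in $\Lambda_{L^C}$ and the inverse of their minimal distance are
tempered, and so is $\|G\|_{L^C}$. If a negligible variable is bounded by a
polynomial in $L$ and in this number of points, then its expectation is
$O(L^{-\infty})$, that is, $O(L^{-p})$ for every $p$.

\subsection{Opening and closing ports}
Let $W\subset\R^2$ be a deterministic bounded Borel set. We call $W$ the
\textit{open region} and the points of $P=Y\cap W$ the \textit{ports}.

For $y\in P$, let $v_y$ be $-(2\pi)^{-1}\log|x-y|$ cut off smoothly to a small
disk about $y$ which contains no other point. Put $g_y=v_y-G^P\cL v_y$ and
$m_{y'y}=r_{y'}(g_y)$. At the energy $E+i\zeta$, the Green formula shows that
the corresponding matrix is symmetric and that its imaginary part is $\zeta$
times a Gram matrix. Hence $m$ is symmetric and $\Im m\geq0$.

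Call the functions $G^P\phi+\sum_{y\in P}q_yg_y$ \textit{outgoing}. When
$\phi=0$, their amplitudes on $P$ are $a=(m+i)q/2$ and $b=(m-i)q/2$. Since
$m+i$ is invertible, an outgoing function is determined by $\phi$ and
$(a_y)_{y\in P}$, which can be prescribed freely. We write it as
\[
G_W\phi+\sum_{y\in P}a_yu_y .
\]
The \textit{scattering matrix}
\[
S^W=\bigl(b_{y'}(u_y)\bigr)_{y',y\in P}=(m-i)(m+i)^{-1}
\]
is a symmetric contraction. We write $S^W_{AB}$ for its block with rows in $A$
and columns in $B$. The objects $G_W,u_y,S^W$ are measurable with respect to
the $\sigma$-field $\cF_W$ generated by all variables except the coupling
constants of the ports.

Suppose that $v$ has compact support, $v,\cL v\in L^2$, and (\ref{bc}) holds
at all points which are not ports. Then
$v-\sum_{y\in P}q_y(v)v_y\in\mathcal D(H^P)$, so $v$ is outgoing. Therefore
\begin{equation}\label{representation}
v=G_W\cL v+\sum_{y\in P}a_y(v)u_y .
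\end{equation}
Take for $v$ a function supported near $y$ with $a_y(v)=1$. We see that the
norm of $u_y$ on $\Lambda_R$ is bounded by a polynomial in $\|G_W\|_{R+1}$ and
the inverse of the minimal distance of the points in $\Lambda_{R+1}$, if
$W\subset\Lambda_R$.

Let $W'\subset W$, $V=W\setminus W'$, $S=S^W$ and
$Z={\rm diag}(z_y)_{y\in Y\cap V}$. The outgoing functions for $W'$ are
obtained from those for $W$ by imposing $a=Zb$ on $V$. At non-real energies
this follows from the uniqueness of $L^2$ solutions. It passes to the limit
because $\det(1-S_{VV}Z)$, a nonzero polynomial in $Z$, is almost surely
nonzero. Thus, almost surely,
\begin{align}
S^{W'}&=S_{W'W'}+S_{W'V}Z(1-S_{VV}Z)^{-1}S_{VW'},\label{closeS}\\
G_{W'}\phi&=G_W\phi+\sum_{y\in Y\cap V}
\bigl(Z(1-S_{VV}Z)^{-1}b(G_W\phi)\bigr)_y\,u_y,\label{closeG}
\end{align}
where $b$ denotes the vector of outgoing amplitudes on $V$. Note that
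$G_\emptyset=G$.

For a set $U$ and a function $f$ on the ports with values in $\R$ or $\R^2$,
define the \textit{energy}
\[
Q^W_U(f)=\frac12\sum_{y,y'\in Y\cap W\cap U}|S^W_{yy'}|^2\,|f(y)-f(y')|^2 .
\]
The associated symmetric bilinear form is $Q^W_U(f,g)$.

\begin{lemma}\label{lemma_closing}
Let $W'\subset W$.
\begin{enumerate}
\item[(i)] We have $\EE\|G_W\|_R^{1/2}\leq CR^5$. For $A,B\subset W'$ we have
$\EE\|S^W_{AB}\|_\HS^{1/2}\leq\EE\|S^{W'}_{AB}\|_\HS^{1/2}$.
\item[(ii)] If $W\setminus W'\subset U$ and $f$ is $\cF_W$-measurable, then
$\EE[Q^{W'}_U(f)\mid\cF_W]\leq Q^W_U(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Replace $Z$ by $zZ$ in (\ref{closeS}) and (\ref{closeG}). We get rational
functions of $z$ without poles in $|z|<1$. By subharmonicity, the square root
of the norm at $z=0$ is at most its mean over $|z|=1$. For $|z|=1$, the matrix
$zZ$ has the same law as $Z$. Taking expectations proves the second assertion,
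and also the first if we choose $W'=\emptyset$ and use (\ref{apriori}).

(ii) It suffices to close one port $y$. Put $c_{jk}=|S_{jk}|^2$. If
$c_{yy}=1$, the other entries in the row of $y$ vanish and nothing changes.
Otherwise the new entries are $S_{jk}+\gamma S_{jy}S_{yk}$ with
$\gamma=z_y/(1-z_yS_{yy})$. The mean of $\gamma$ is $0$ and that of
$|\gamma|^2$ is $(1-c_{yy})^{-1}$. Since $S$ is symmetric, the mean of the new
weight is $c_{jk}+c_{jy}c_{ky}/(1-c_{yy})$.

Let $j,k$ run over the remaining ports in $U$, so that
$\sum_jc_{jy}\leq1-c_{yy}$. Then
\[
\frac12\sum_{j,k}c_{jy}c_{ky}|f(j)-f(k)|^2
\leq(1-c_{yy})\sum_jc_{jy}|f(j)-f(y)|^2 .
\]
So the mean energy gained does not exceed the energy of the removed edges.
\end{proof}

\section{Absorbing walls}
Let $u\in L^2(U)$ satisfy $\cL u=0$ in an open set $U$, and (\ref{bc}) on
$\Gamma'\cap U$. We call $u$ a \textit{background solution} if $q_y(u)=0$ on
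$Y\cap U$. We call it an \textit{open solution} if $a_y(u)=0$ on $Y\cap U$,
and a \textit{closed solution} if (\ref{bc}) holds on $Y\cap U$. In this
section we show that open solutions decay rapidly.

\subsection{A sampling inequality}
Let $D$ be a large integer, $\eta=1/20$ and $\delta=\exp(-D^\eta)$.

\begin{proposition}\label{proposition_sampling}
There is $C$ such that, with probability tending to $1$ as $D\to\infty$, every
open solution $u$ in $\Lambda_{9D}$ satisfies
\begin{equation}\label{sampling}
\|u\|_{\Lambda_{2D}}^2\leq D^C\Bigl(\sum_{y\in Y\cap\Lambda_{9D}}|b_y(u)|^2
+\delta^2\|u\|_{\Lambda_{9D}}^2\Bigr).
\end{equation}
\end{proposition}

The reason is that the solutions have only about $D$ effective degrees of
freedom, while there are about $\rho_1D^2$ sample points. The determinant
identity used in Step 3 is known in learning theory as the elliptical
potential argument \cite{APS}.

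\begin{proof}
\textit{Step 1. Preliminaries.} With probability tending to $1$, we have
$\|G'\|_{10D}\leq D^{12}$, and each unit lattice square in $\Lambda_{10D}$
contains at most $\log D$ background points. Fix such a background. Let
$\mathcal V$ be the Hilbert space of background solutions in $\Lambda_{9D}$.
It does not depend on $Y$. Put $d(x)=\min(1,\dist(x,\Gamma'))$.

Let $\Omega\subset\Lambda_{9D-1}$ be a square whose boundary has distance at
least $t$ from $\Gamma'$, where $D^{-2}\leq t\leq1$. Mollify $1_\Omega$ on the
scale $t/4$ to get $\chi$. From $\chi v=G'\cL(\chi v)$ and (\ref{elliptic}) we
obtain, for $v\in\mathcal V$ and $\Lambda_2(x)\subset\Omega$,
\begin{equation}\label{maximum}
|v(x)|\leq D^Cd(x)^{-1}\sup\{|v(x')|\,;\ \dist(x',\partial\Omega)\leq t/2\}.
\end{equation}

We consider equivalent Hilbert norms $N$ on $\mathcal V$ with
$N(v)\geq\delta\|v\|_{\Lambda_{9D}}$. For $x\notin\Gamma'$ put
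\[
\lambda_N(x)=\sup_{v\neq0}\frac{|v(x)|}{N(v)},\qquad
\Phi(x)=d(x)^\beta\lambda_N(x).
\]
The constant $\beta>1$ is chosen in Step 2. A unit lattice square is
\textit{hot} for $N$ if $\Phi>2$ somewhere in it.

\textit{Step 2. Hot squares occupy area.} Let $x_0\in\Lambda_{7D}$ and
$\Phi(x_0)>2$. We claim that within distance $CD^\eta$ of $x_0$ there is a
disk of radius $cD^{-\eta}$ on which $\lambda_N\geq1$ and $d\geq1/D$.

Starting from $x_0$, move to a point within maximum distance $4$ where $\Phi$
is more than twice as large, as long as this is possible. By (\ref{elliptic})
we have $\Phi\leq C/\delta$, so we stop at a point $x$ after at most $CD^\eta$
moves.

By the pigeonhole principle, some square $\Lambda_r(x)$ with $2\leq r\leq3$
has its boundary at distance at least $c/\log D$ from $\Gamma'$. Then
(\ref{maximum}) gives
\[
\Phi(x)\leq D^Cd(x)^{\beta-1}(C\log D)^\beta\cdot2\Phi(x).
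\]
We fix $\beta$ so large that this forces $d(x)\geq D^{-\eta}$ for large $D$.

On $B_{d(x)/2}(x)$ we have $\lambda_N\leq2^{\beta+1}\lambda_N(x)$. Choose $v$
with $N(v)=1$ and $|v(x)|=\lambda_N(x)>2$. By (\ref{elliptic}),
$|\nabla v|\leq C\lambda_N(x)/d(x)$ on $B_{d(x)/4}(x)$. So $|v|\geq1$ on
$B_{cd(x)}(x)$, which proves the claim.

\textit{Step 3. One round of sampling.} For an integer $t$, call
$\Lambda_{t+1}\setminus\Lambda_t$ the ring $t$. Let $j\in\{6,4\}$ and
$A=\Lambda_{(j+1)D}\setminus\Lambda_{(j-1)D}$. Suppose that $N$ is independent
of $Y\cap A$, and that some ring $t$ with $(j+1)D+2\leq t\leq8D$ contains at
most $n$ hot squares. For a suitable constant $C_1$ put
\[
N'(v)^2=D^{2C_1}N(v)^2+\sum_{y\in Y\cap A}|v(y)|^2 .
\]
We claim that, with conditional probability tending uniformly to $1$, some
ring $t'$ with $|t'-jD|\leq D/2$ contains at most $(n+1)D^{7\eta-1}$ squares
which are hot for $N'$.

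For each hot square in the ring $t$, we impose linear conditions on $v$ in the
disk of radius $3$ about its center. We require that all charges vanish, and
that the angular Fourier modes of order at most $CD^\eta$ vanish. The regular
solution of angular order $k\neq0$ has radial part $r^{|k|}(1+O(1/|k|))$.
Hence $|v|\leq\delta\|v\|_{\Lambda_{9D}}\leq N(v)$ on the square. These
conditions define a subspace $\mathcal V_0$ of codimension at most $CnD^\eta$.

On the other squares of the ring we have $|v|\leq2d^{-\beta}N(v)$. The middle
half of the ring contains a square contour at distance at least $D^{-2}$ from
$\Gamma'$. By (\ref{maximum}) we can choose $C_1\geq3$ such that
\begin{equation}\label{small_inside}
|v(x)|\leq D^{C_1-3}N(v)\qquad
(v\in\mathcal V_0,\ x\in A^\circ:=\{x\in A\,;\ d(x)\geq1/D\}).
\end{equation}

Let $k=\lfloor\rho_1|A^\circ|/2\rfloor$, which is of order $D^2$. Let
$y_1,\dots,y_k$ be independent and uniform in $A^\circ$. We can couple them
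with $Y$ so that they all belong to $Y$ with probability tending to $1$. Put
\[
N_i(v)^2=D^{2C_1}N(v)^2+\sum_{l\leq i}|v(y_l)|^2,
\]
and let $T$ be the operator representing the form $N_k^2-N_0^2$ in the inner
product of $N_0$.

The rank of $T$ is at most $k$, and $\|T\|\leq D^C\delta^{-2}$ by
(\ref{elliptic}). By (\ref{small_inside}) and the min-max principle, all but
$CnD^\eta$ eigenvalues of $T$ are at most $kD^{-6}$. The formula for the
determinant of a rank one perturbation now gives
\[
\sum_{i=1}^k\log\bigl(1+\lambda_{N_{i-1}}(y_i)^2\bigr)
=\log\det(1+T)\leq C(n+1)D^{2\eta}.
\]
The point $y_i$ is independent of $N_{i-1}$, and
$\lambda_{N_k}\leq\lambda_{N_{i-1}}$. Taking expectations, we obtain
\[
\EE\,\bigl|\{x\in A^\circ\,;\ \lambda_{N_k}(x)\geq1\}\bigr|
\leq C(n+1)D^{2\eta}.
\]

When all $y_i$ belong to $Y$, we have $\lambda_{N'}\leq\lambda_{N_k}$. By Step
2, each square which is hot for $N'$ and lies in one of the rings $t'$ then
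produces a disk of area $cD^{-2\eta}$ in the above set. These disks overlap at
most $CD^{2\eta}$ times. By the Markov inequality, with probability tending to
$1$ there are at most $(n+1)D^{7\eta}$ such squares. There are at least $D$
rings $t'$, and the claim follows.

\textit{Step 4. Conclusion.} Apply Step 3 with
$N=\delta\|\cdot\|_{\Lambda_{9D}}$, $j=6$, $t=8D$ and $n=CD$. We get a ring
with at most $CD^{7\eta}$ hot squares. Apply Step 3 again, with the new norm,
this ring, and $j=4$. Since $14\eta<1$, we get a ring without hot squares. Use
(\ref{maximum}) for a contour in this ring, in its $L^2$ form
$\|\chi v\|\leq D^{12}\|\cL(\chi v)\|$. This gives
\begin{equation}\label{sampling_background}
\|v\|^2_{\Lambda_{2D}}\leq D^C\Bigl(\sum_{y\in Y\cap\Lambda_{7D}}|v(y)|^2
+\delta^2\|v\|^2_{\Lambda_{9D}}\Bigr)\qquad(v\in\mathcal V).
\end{equation}

With probability tending to $1$, all points of
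$\Gamma_\omega\cap\Lambda_{10D}$ are $D^{-2}$-separated. For
$y\in Y\cap\Lambda_{9D}$ put $g'_y=v_y-G'\cL v_y$. Then
$\|g'_y\|_{\Lambda_{10D}}\leq D^C$, and $|r_{y'}(g'_y)|\leq D^C$ for
$y'\in Y\cap\Lambda_{9D}$ by (\ref{charge}). An open solution $u$ has
$|q_y|=|r_y|=|b_y|$ on $Y$, and $v=u-\sum_yq_y(u)g_y'$ belongs to
$\mathcal V$. Applying (\ref{sampling_background}) to $v$ gives
(\ref{sampling}).
\end{proof}

\subsection{Decay in an open region}
\begin{proposition}\label{proposition_screening}
The supremum of $\|u\|_{\Lambda_1}/\|u\|_{\Lambda_h}$ over all nonzero open
solutions in $\Lambda_h$ is negligible as $h\to\infty$.
\end{proposition}
\begin{proof}
Let $D=\lfloor h^\kappa\rfloor$ with a small $\kappa>0$, and tile the plane by
the squares $\Lambda_D(2Dj)$, $j\in\Z^2$. Call a tile \textit{good} if the
translate of (\ref{sampling}) to $2Dj$ holds and the points in
$\Lambda_{9D}(2Dj)$ are $D^{-2}$-separated. This event depends only on the
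configuration in $\Lambda_{9D}(2Dj)$, and its probability tends to $1$. Two
tiles are neighbors if their closures meet.

Put $\varphi=0$ on tiles not contained in $\Lambda_{h/2}$. On any other tile,
let $\varphi$ be the least number of good tiles contained in $\Lambda_{h/2}$
on a path from that tile to a tile of the first kind. The values of $\varphi$
on neighbors differ by at most $1$. If they differ, the tile with the larger
value is good.

There are at most $16^n$ ways to choose a self-avoiding path of $n$ tiles from
the origin and a subset of it. Any $n/2$ tiles contain $cn$ independent ones.
Hence, outside an event of probability $e^{-ch/D}$, the central tile has
$\varphi\geq h/(20D)$. We assume this.

Let $\|u\|_{\Lambda_h}=1$. Let $U_k$ be the union of the closed tiles with
$\varphi\geq k$, and put $A_k=\sum_{y\in Y\cap U_k}|b_y(u)|^2$. By
(\ref{charge}), $A_1$ is tempered. Let $\chi_k$ be a cut-off along the
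boundary of $\{x\,;\ \dist(x,U_k^c)>10\}$. Its transition region lies in good
tiles with $\varphi=k$. Let $T_k$ be the union of these tiles. By
(\ref{sampling}),
\begin{equation}\label{layer}
\|u\|_{T_k}^2\leq D^C(A_{k-4}-A_{k+5}+\delta^2)\qquad(k\geq5).
\end{equation}
On the other hand, (\ref{flux}) for $\chi_ku$ and (\ref{commutator}) give
$A_{k+5}\leq A_{k+1}\leq D^C\|u\|_{T_k}^2$. Therefore
\[
A_{k+5}\leq(1-D^{-C_2})A_{k-4}+\delta^2,
\]
where $C_2$ does not depend on $\kappa$.

Choose $\kappa$ with $\kappa(C_2+1)<1/2$, and let
$k=\lfloor h/(40D)\rfloor$. By iteration, $A_{k-4}$ is negligible. By
(\ref{layer}) and (\ref{commutator}), so is $\|\cL(\chi_ku)\|$. Finally,
$\chi_ku=G_{\Lambda_h}\cL(\chi_ku)$ by (\ref{representation}), and
$\|G_{\Lambda_h}\|_h$ is tempered by Lemma \ref{lemma_closing} (i). Since
$\chi_k=1$ on $\Lambda_1$, the assertion follows.
\end{proof}

\begin{lemma}\label{lemma_wall}
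Let $W\subset\Lambda_{L^{10}}$ and $h\geq L^{1/20}$. The following quantities
are negligible, simultaneously for all squares $\Omega$ with
$(\partial\Omega)_h\subset W$ and all ports
$y\in\Omega\setminus(\partial\Omega)_h$.
\begin{enumerate}
\item[(i)] $1-\sum_{y'\in\Omega}|S^W_{y'y}|^2$, and hence
$\sum_{y'\notin\Omega}|S^W_{y'y}|^2$.
\item[(ii)] $|S^W_{y'y}-\widetilde S_{y'y}|$ for ports $y'\in\Omega$. Here
$\widetilde S$ is the scattering matrix for an open region
$\widetilde W\subset\Lambda_{L^{10}}$ and a configuration $\widetilde\omega$
with the same law as $\omega$, such that $(\widetilde\omega,\widetilde W)$ and
$(\omega,W)$ coincide in $(\Omega)_h$.
\item[(iii)] The norm of $G_W\phi$ on $\Lambda_{L^{10}}\setminus\Omega$, for
all $\phi$ of norm $1$ supported in $\Omega\setminus(\partial\Omega)_h$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $u_y$ has tempered norm on $\Lambda_{L^{10}}$ and is an open
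solution in $(\partial\Omega)_h$. Apply Proposition
\ref{proposition_screening} to all squares $\Lambda_{h/2}(x)$ with
$x\in\Z^2\cap\Lambda_{L^{10}}$. It shows that $u_y$ is negligible on
$(\partial\Omega)_3$. So the amplitudes of $u_y$ in $(\partial\Omega)_2$ are
negligible, and so is $\psi=\cL(\chi u_y)$, where $\chi$ is a cut-off along
$\partial\Omega$.

Now (i) follows from (\ref{flux}) for $\chi u_y$. By (\ref{representation})
for the second system, $\chi u_y=\widetilde u_y+\widetilde G_{\widetilde W}\psi$,
and (ii) follows from (\ref{charge}). For $u=G_W\phi$ we find in the same way
that $\chi u=u+G_W\psi$ with a negligible $\psi$. This proves (iii).
\end{proof}

\section{Decay of the Green function}
\subsection{The energy of a hole}
By a \textit{hole} we mean a square of closed points surrounded by an open
region. Let $\iota(x)=x$ be the identity map of $\R^2$. For large $L$ put
\[
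w=L^{1/10},\quad\ell=L+5w,\quad
\cQ_L=Q^{\Lambda_{2L}\setminus\Lambda_L}_{\Lambda_{L+w}}(\iota),\quad
\sigma(L)=L^{-2}\,\EE\cQ_L .
\]
The number $\sigma(L)$ is finite, and plays the role of the conductivity at
the scale $L$. Let $\cQ_L(x)$ be defined like $\cQ_L$, with all squares
centered at $x$. The next lemma says that different holes contribute
additively.

\begin{lemma}\label{lemma_additive}
Let $U$ be a square with $(U)_w\subset\Lambda_R$, where $R\leq L^{10}$. Let
$\Lambda_\ell(x_i)$ be disjoint squares in $U$, and put
$W=\Lambda_R\setminus\bigcup_i\Lambda_L(x_i)$. Let $f$ have Lipschitz constant
at most $C$. Denote its Lipschitz constants on $\Lambda_{L+w}(x_i)$ and on
$\Lambda_w(y)$ by $\kappa_i$ and $\kappa(y)$. Then, up to a negligible error
with expectation $O(L^{-\infty})$,
\[
Q^W_U(f)\leq\sum_i\kappa_i^2\,\cQ_L(x_i)+Cw^2\sum_{y\in Y\cap W\cap U}\kappa(y)^2 .
\]
\end{lemma}
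\begin{proof}
We use Lemma \ref{lemma_wall} with $h=w/4$. First take
$\Omega=\Lambda_{L+2w}(x_i)$. By (ii), the pairs of ports in
$\Lambda_{L+w}(x_i)$ contribute at most $\kappa_i^2\cQ_L(x_i)$. By (i), the
pairs in two different such squares are negligible.

Every other pair contains a port $y$ with $\Lambda_w(y)\subset W$. By (i) with
$\Omega=\Lambda_{w/2}(y)$, only partners in $\Omega$ matter. Their total
weight is at most $1$, so they contribute at most $Cw^2\kappa(y)^2$.
\end{proof}

\begin{proposition}\label{proposition_limit}
The limit $\sigma_\infty=\lim_{L\to\infty}\sigma(L)$ exists and is finite.
\end{proposition}
\begin{proof}
Let $L^2\leq R\leq L^4$ and $U=\Lambda_{R+R^{1/10}}$. Let $x_i$ be the points
of $2\ell\Z^2$ with $\Lambda_\ell(x_i)\subset\Lambda_R$; there are at most
$R^2/L^2$ of them. For $W=\Lambda_{2R}\setminus\bigcup_i\Lambda_L(x_i)$ we
have $|W\cap U|\leq C(R^2w/L+RL)$. By Lemma \ref{lemma_closing} (ii) and Lemma
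\ref{lemma_additive},
\[
\sigma(R)\leq R^{-2}\,\EE Q^W_U(\iota)\leq\sigma(L)+CL^{-1/2}.
\]
Every $R\geq L^2$ is reached from $L$ by finitely many such steps, and the
errors add up to at most $CL^{-1/2}$. Thus
$\limsup_{R\to\infty}\sigma(R)\leq\sigma(L)+CL^{-1/2}$ for all large $L$,
which proves the assertion.
\end{proof}

\subsection{Vanishing of the energy}
\begin{proposition}\label{proposition_vanishing}
$L^{-2}\cQ_L\to0$ in probability as $L\to\infty$.
\end{proposition}
\begin{proof}
Fix an integer $K\geq10$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to
$L\to\infty$ with $K$ fixed, while $C$ is independent of $K$. Put
$R=(2K^2+1)\ell$ and $U=\Lambda_{R+R^{1/10}}$. The open region
\[
W=\Lambda_{2R}\setminus\bigcup_{|j|_\infty\leq K^2}\Lambda_L(2\ell j)
\]
contains an inner, a middle and an exterior ring,
\[
I=\Lambda_\ell\setminus\Lambda_L,\quad
M=\Lambda_{(2K+1)\ell+5w}\setminus\Lambda_{(2K+1)\ell-5w},\quad
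X=\Lambda_{2R}\setminus\Lambda_R .
\]
Let $f$ be one of the two coordinate functions, and put $g=1_If$.

\textit{Step 1. The first variation is small.} By Lemma \ref{lemma_closing}
(ii) and Lemma \ref{lemma_additive},
\[
\sigma(R)R^2=\EE Q^X_U(\iota)\leq\EE Q^{X\cup I}_U(\iota)\leq\EE Q^W_U(\iota)
\leq(2K^2+1)^2\sigma(L)L^2+o(L^2).
\]
By Proposition \ref{proposition_limit}, the two ends differ by $o(L^2)$. The
first inequality holds for each coordinate separately. Writing
$Q=Q_U^{X\cup I}$, we conclude that $\EE Q(f)-\EE Q^X_U(f)=o(L^2)$.

On $X\cup I$ the function $g$ agrees with a function of bounded Lipschitz
constant. The same two lemmas therefore give $\EE Q(g)=O(L^2)$.

Let $t>0$, and let $s=\pm1$ be the sign of $Q(f,g)$, which is
$\cF_{X\cup I}$-measurable. Since $f-tsg=f$ on $X$, Lemma \ref{lemma_closing}
(ii) gives
\[
\EE Q^X_U(f)\leq\EE Q(f-tsg)=\EE Q(f)-2t\,\EE|Q(f,g)|+t^2\,\EE Q(g).
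\]
Letting $L\to\infty$ and then $t\to0$, we obtain
\begin{equation}\label{variation}
\EE|Q(f,g)|=o(L^2).
\end{equation}

\textit{Step 2. The middle ring is weakly coupled.} Put $S=S^{X\cup I\cup M}$
and
\[
\theta=\#(Y\cap M)-\|S_{MM}\|_\HS^2 .
\]
By Lemma \ref{lemma_wall} (i) with $\Omega=U$, the variable $\theta$ equals
$Q^{X\cup I\cup M}_U(1_M)$ up to a negligible error.

Let $\psi(x)$ be $0$ for $|x|_\infty\leq\ell$ and for $|x|_\infty\geq R$. Let
it be $1$ for $2K\ell\leq|x|_\infty\leq(2K+2)\ell$, and affine in
$\log|x|_\infty$ in the two remaining regions. Then $\psi=1_M$ on
$X\cup I\cup M$. Its Lipschitz constant near the hole with index $j$ is at
most $C/((1+|j|)L\log K)$. Lemma \ref{lemma_closing} (ii), Lemma
\ref{lemma_additive} and the boundedness of $\sigma(L)$ give
\begin{equation}\label{capacity}
\EE\theta\leq\frac{C}{(\log K)^2}\sum_{|j|_\infty\leq K^2}\frac1{(1+|j|)^2}+o(1)
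\leq\frac C{\log K}+o(1).
\end{equation}
It is here that we need the dimension to be two.

\textit{Step 3. An analytic function.} Embed $S$ in the unitary matrix
\[
\begin{pmatrix}S&(1-SS^*)^{1/2}\\(1-S^*S)^{1/2}&-S^*\end{pmatrix}.
\]
Reorder the indices so that the ports in $M$ come last. Write the result as
$\left(\begin{smallmatrix}A&T_1\\T_2&B\end{smallmatrix}\right)$, where
$B=S_{MM}$. By unitarity,
\begin{equation}\label{defect}
\tr(1-AA^*)=\|T_1\|_\HS^2=\theta .
\end{equation}
For a diagonal matrix $Z$ indexed by $Y\cap M$, put
\[
A(Z)=A+T_1Z(1-BZ)^{-1}T_2 .
\]
This is a contraction when $Z$ lies in the open unit polydisk, and it is
unitary for almost every $Z$ on the torus. By (\ref{closeS}), for the true
phases $Z$ its block on $X\cup I$ is $S^{X\cup I}$.

Let $\mathbf f$ and $\mathbf g$ be the diagonal matrices which equal $f$ and
$g$ on the ports in $(X\cup I)\cap U$ and vanish at all other indices. With
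$\adj$ denoting the adjugate matrix, define
\[
F(Z)=\tr\Bigl(\mathbf g\bigl(\det A(Z)\,\mathbf f-A(Z)\,\mathbf f\adj A(Z)\bigr)\Bigr).
\]
This function is bounded and analytic in the polydisk. So $|F(0)|$ is at most
the mean of $|F|$ over the torus.

On the torus we have $\adj A(Z)=\det A(Z)\,A(Z)^*$ and $|\det A(Z)|=1$. Hence
\[
|F(Z)|=\Bigl|\sum_{y\in Y\cap I}f(y)\Bigl(f(y)-\sum_{y'\in U}
|S^{X\cup I}_{yy'}|^2f(y')\Bigr)\Bigr| .
\]
The expression inside the absolute value differs from $Q(f,g)$ by
\[
\sum_{y\in Y\cap I}f(y)^2\Bigl(1-\sum_{y'\in U}|S^{X\cup I}_{yy'}|^2\Bigr),
\]
which is negligible by Lemma \ref{lemma_wall} (i). Thus (\ref{variation})
implies
\begin{equation}\label{center}
\EE|F(0)|=o(L^2).
\end{equation}

\textit{Step 4. The value at the center.} Suppose $\theta\leq1/2$. By
(\ref{defect}), we have $|\det A|^2\geq1-\theta\geq1/2$ and
$\|A^{-1}\|^2\leq2$. Moreover
\[
F(0)=\det A\cdot\tr\bigl(\mathbf g(\mathbf f-A\mathbf fA^{-1})\bigr).
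\]
Apply Lemma \ref{lemma_wall} (i) with $\Omega=\Lambda_{(2K+1)\ell}$. Since $S$
is symmetric, it shows that both blocks of $A$ which connect $I$ with the
other indices are negligible. So, up to a negligible error, the trace equals
$\tr(\mathbf g^2-\mathbf gS_{II}\mathbf gS_{II}^{-1})$.

We have $S_{II}^{-1}-S_{II}^*=S_{II}^{-1}(1-S_{II}S_{II}^*)$. By
(\ref{defect}), its trace norm is at most $2\theta$ up to a negligible error.
Also $\|\mathbf g\|\leq\ell$, and
\[
\tr(\mathbf g^2-\mathbf gS_{II}\mathbf gS_{II}^*)\geq Q^{X\cup I\cup M}_I(f)
\]
because $S_{II}$ is a symmetric contraction. On the event $\theta\leq1/2$ we
therefore have, up to a negligible error,
\[
Q^{X\cup I\cup M}_I(f)\leq2|F(0)|+2\ell^2\theta .
\]

By Lemma \ref{lemma_wall} (ii), the sum of the left hand sides over the two
coordinates is at least $\cQ_L$, up to a negligible error. From
(\ref{capacity}), (\ref{center}) and the Markov inequality we obtain, for
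$0<\epsilon<1$,
\[
\limsup_{L\to\infty}\PP(\cQ_L>\epsilon L^2)\leq\frac C{\epsilon\log K}.
\]
Since $K$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Decay faster than any power}
\begin{proposition}\label{proposition_power}
$\|1_{\Lambda_1(x)}G1_{\Lambda_1}\|$ is negligible as $|x|\to\infty$.
\end{proposition}
\begin{proof}
Put $O_L(x)=\Lambda_{5L}(x)\setminus\Lambda_{3L}(x)$. We measure the flux
which escapes from $\Lambda_L$ by
\[
\theta_L=\#(Y\cap\Lambda_L)
-\bigl\|S^{\Lambda_L\cup O_L(0)}_{\Lambda_L\Lambda_L}\bigr\|_\HS^2,
\qquad\tau(L)=\EE\,\theta_L^{1/4}.
\]

\textit{Step 1. $\tau(L)\to0$.} Let $f$ be $1$ on $\Lambda_L$ and $0$ outside
$\Lambda_{3L}$, with Lipschitz constant $C/L$. By Lemma \ref{lemma_wall} (i),
$\theta_L$ equals $Q^{\Lambda_L\cup O_L(0)}_{\Lambda_{4L}}(f)$ up to a
negligible error.

Define $L_1$ by $L_1+5L_1^{1/10}=L$, and put
$W=\Lambda_{5L}\setminus\bigcup_{|j|_\infty=1}\Lambda_{L_1}(2Lj)$. By Lemma
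\ref{lemma_closing} (ii), the conditional Jensen inequality and Lemma
\ref{lemma_additive},
\[
\tau(L)\leq\EE\,Q^W_{\Lambda_{4L}}(f)^{1/4}+o(1)
\leq C\,\EE(L^{-2}\cQ_{L_1})^{1/4}+o(1).
\]
Here we used that $\kappa(y)$ vanishes on $W$ outside a set of area $O(Lw)$.
The variables $L^{-2}\cQ_{L_1}$ have bounded means and tend to $0$ in
probability. Hence $\tau(L)\to0$.

\textit{Step 2. Two distant squares.} Let $J=\Lambda_L(x)$ and
$J'=\Lambda_L(x')$, where $10L\leq|x-x'|_\infty\leq100L$. We claim that
\begin{equation}\label{twobox}
\EE\|S^{J\cup J'}_{J'J}\|_\HS^{1/2}\leq C\tau(L)^2+O(L^{-\infty}).
\end{equation}
Put $V=O_L(x)\cup O_L(x')$ and $S=S^{J\cup J'\cup V}$. By Lemma
\ref{lemma_wall} (i), $S_{J'J}$ is negligible. In (\ref{closeS}), replace $Z$
by $zZ$ and average over $|z|=1$ by Lemma \ref{lemma_weak} (ii). This bounds
the left hand side of (\ref{twobox}) by
\[
C\,\EE\bigl[\|S_{J'V}\|_\HS^{1/2}\|S_{VJ}\|_\HS^{1/2}\bigr]+O(L^{-\infty}).
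\]
We have $\|S_{VJ}\|_\HS^2\leq\#(Y\cap J)-\|S_{JJ}\|_\HS^2$. In the right hand
side, replace the open region by $J\cup O_L(x)$, and replace the configuration
outside $\Lambda_{5L}(x)$ by an independent copy. By Lemma \ref{lemma_wall}
(ii) with $\Omega=\Lambda_{4L}(x)$, the change is negligible.

Do the same for $J'$ with another independent copy. The squares
$\Lambda_{5L}(x)$ and $\Lambda_{5L}(x')$ are disjoint. So the two resulting
variables are independent, and each has the law of $\theta_L$. This proves
(\ref{twobox}).

\textit{Step 3. Contraction.} By Lemma \ref{lemma_wall} (i), $\theta_{5L}$
equals, up to a negligible error, the squared Hilbert--Schmidt norm of the
block from $\Lambda_{5L}$ to $O_{5L}(0)$. Tile these two sets by squares
$\Lambda_L(2Lj)$. For each of the boundedly many pairs of tiles $J,J'$, close
all other ports by Lemma \ref{lemma_closing} (i) and apply (\ref{twobox}). We
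obtain
\[
\tau(5L)\leq C\tau(L)^2+O(L^{-\infty}).
\]
By Step 1, for each $p$ we have $\tau(5L)\leq5^{-p-1}\tau(L)+L^{-p-1}$ when
$L$ is large. Since $\tau$ is locally bounded, $\tau(L)=O(L^{-\infty})$. By
(\ref{twobox}), $S^{J\cup J'}_{J'J}$ is negligible.

\textit{Step 4. The closed system.} Let $L=|x|_\infty/10$, $J=\Lambda_L$,
$J'=\Lambda_L(x)$, $W=J\cup J'$ and $S=S^W$. Apply (\ref{closeG}) with
$W'=\emptyset$ to $\phi$ supported in $\Lambda_1$, $\|\phi\|=1$.

By Lemma \ref{lemma_wall} (iii) with $\Omega=\Lambda_{L/2}$, the function
$G_W\phi$ and its amplitudes are negligible on $J'$. By Proposition
\ref{proposition_screening}, $u_y$ is negligible on $\Lambda_1(x)$ for
$y\in J$. All other factors in (\ref{closeG}) are tempered; for $(1-SZ)^{-1}$
this follows from Lemma \ref{lemma_weak} (ii). It remains to consider the
block
\[
\bigl((1-SZ)^{-1}\bigr)_{J'J}
=(1-S_{J'J'}Z_{J'})^{-1}\,S_{J'J}Z_J\,\bigl((1-SZ)^{-1}\bigr)_{JJ}.
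\]
The outer factors are tempered, again by Lemma \ref{lemma_weak} (ii). The
middle factor is negligible by Step 3.
\end{proof}

\subsection{Exponential decay}
Proposition \ref{proposition_power} is more than enough to start the
multiscale analysis at fixed energy \cite{FS,DK}. We give the argument in the
form needed here.

\begin{proposition}\label{proposition_exponential}
There is $m>0$ such that, almost surely,
$\|G\phi\|_{\Lambda_1(x)}=O(e^{-m|x|})$ for every compactly supported
$\phi\in L^2(\R^2)$.
\end{proposition}
\begin{proof}
For $x\in\Z^2$ write $[u]_x=\|u\|_{\Lambda_1(x)}$. Distances are taken in the
maximum norm. Call $x$ \textit{$(L,a)$-regular} if every closed solution in
$\Lambda_{L+1}(x)$ satisfies
\[
[u]_x\leq e^{-a}\max_{|x'-x|_\infty\leq L}[u]_{x'} .
\]
This event depends only on the configuration in $\Lambda_{L+1}(x)$.

Let $L'=\lfloor L^{3/2}\rfloor$. By the identity $\chi u=G\cL(\chi u)$,
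(\ref{commutator}) and (\ref{apriori}), there is $C_3$ with the following
property. For large $L$, with probability at least $1-L^{-40}$,
\begin{equation}\label{nonresonant}
\max_{|x-z|_\infty\leq3L}[u]_x\leq L^{C_3}\max_{4L\leq|x-z|_\infty\leq5L}[u]_x
\end{equation}
for all sites $z\in\Lambda_{L'}$ and all closed solutions in
$\Lambda_{5L+1}(z)$.

Suppose that $a\geq(C_3+1)\log L$, and that the origin is $(L,a)$-regular with
probability at least $1-L^{-20}$. Outside an event of probability
$L^{-40}+CL'^4L^{-40}\leq L'^{-20}$, the inequality (\ref{nonresonant}) holds
and all irregular sites in $\Lambda_{L'}$ lie within $3L$ of one site $z$.

Let $u$ be a closed solution in $\Lambda_{L'+1}$ with $[u]_0>0$. We construct
a walk from the origin. From a regular site we move by at most $L$, so that
$[u]$ grows at least by the factor $e^a$. From an irregular site we use
(\ref{nonresonant}) and then regularity. This moves us to a site within $6L$
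of $z$, and $[u]$ grows at least by the factor $e^aL^{-C_3}\geq2$.

Since $[u]$ is bounded, the walk leaves $\Lambda_{L'-10L}$, and we stop there.
All moves of the second kind begin and end within $6L$ of $z$. So there are at
least $L'/L-22$ moves of the first kind. Thus the origin is $(L',a')$-regular,
where $a'=a(L'/L-22)$, with probability at least $1-L'^{-20}$. Clearly
$a'\geq(C_3+1)\log L'$.

By Proposition \ref{proposition_power}, (\ref{commutator}) and
$\chi u=G\cL(\chi u)$, the hypothesis holds for a large integer $L_0$ and
$a_0=(C_3+1)\log L_0$. Iteration gives sequences $L_k,a_k$ with
$\inf_ka_k/L_k>0$.

By the Borel--Cantelli lemma, almost surely all sites in $\Lambda_{2L_{k+2}}$
are $(L_k,a_k)$-regular for large $k$. Likewise $\|G\|_R=O(R^{14})$ almost
surely, by (\ref{apriori}). Let $L_{k+1}\leq|x|_\infty\leq L_{k+2}$ with $k$
large. Starting from $x$, we can apply regularity to $G\phi$ at least
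$\lfloor|x|_\infty/(2L_k)\rfloor$ times without meeting $\supp\phi$. This
proves the assertion.
\end{proof}

\section{Pure point spectrum}
\subsection{A uniqueness property of the Cauchy points}
For a Borel set $J\subset\R$ put
$\mathcal N(J)=\EE\|1_{\Lambda_{1/2}}1_J(H')\|_\HS^2$. This is the density of
states measure of the background. It is locally finite by (\ref{HS}).

Let $J$ be bounded and $0\neq v\in\Ran1_J(H')$. The function
$(\cosh(t\sqrt{H'})v)(x)$ is harmonic on $(\R^2\setminus\Gamma')\times\R$. So
$v$ is real analytic on the connected set $\R^2\setminus\Gamma'$, and
\begin{equation}\label{nonvanishing}
v(y)\neq0\quad\mbox{for almost every }y\in\R^2 .
\end{equation}

\begin{lemma}\label{lemma_uniqueness}
\begin{enumerate}
\item[(i)] The measure $\mathcal N$ has no atoms.
\item[(ii)] Let $J$ be a bounded interval with $\mathcal N(J)<\rho_1$. Then,
almost surely, no nonzero $v\in\Ran1_J(H')$ vanishes on $Y$.
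\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose $\mathcal N(\{E\})>0$. By ergodicity, $H'$ almost surely has an
eigenfunction $v$ with eigenvalue $E$. Add a point $y$ with $v(y)\neq0$ and an
arbitrary coupling constant. Let $u$ be any eigenfunction of the new operator
with eigenvalue $E$.

Then $u-q_y(u)v_y\in\mathcal D(H')$, and $H'-E$ maps this function to
$-q_y(u)\cL v_y$. Pairing with $v$ and using (\ref{green}), we get
$q_y(u)v(y)=0$. Thus $q_y(u)=0$.

By (\ref{nonvanishing}) and the Mecke formula, almost surely every
eigenfunction of $H'$ with eigenvalue $E$ has zero charge at every point of
$\Gamma'$. It is then an $L^2$ eigenfunction of the free Laplacian, which is
impossible.

(ii) Let $p$ be the probability that such a $v$ exists. For $y\notin\Gamma'$,
let $k_y\in\Ran1_J(H')$ represent the evaluation at $y$. Give the points of
$Y$ independent uniform labels in $[0,1]$. For $y\in Y$, take the component of
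$k_y$ orthogonal to all $k_{y'}$ with $y'\in Y$ of smaller label. Let $e_y$ be
this component normalized, or $0$ if it vanishes.

The nonzero $e_y$ form an orthonormal system in $\Ran1_J(H')$. By stationarity
and the Bessel inequality,
\[
\EE\sum_{y\in Y\cap\Lambda_{1/2}}\|e_y\|^2
=\EE\sum_{y\in Y}\|e_y\|_{\Lambda_{1/2}}^2\leq\mathcal N(J).
\]
If $v$ vanishes on $Y$ and we add a point $y$ with $v(y)\neq0$, then
$e_y\neq0$. By (\ref{nonvanishing}) and the Mecke formula, the left hand side
is therefore at least $\rho_1p$. So $p<1$, and ergodicity gives $p=0$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem_main}}
We first adapt the argument of Simon--Wolff \cite{SW} to one point $y\in Y$.
Let $H^y=H^{\{y\}}$, and let $H_\alpha$ be the operator $H$ with $\alpha_y$
replaced by $\alpha$. By the Mecke formula, we may treat $H^y$ as a copy of
$H$, and $\alpha_y$ as an independent Cauchy variable.

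For non-real $\lambda$, let $g_\lambda\in L^2$ solve
$(-\Delta-\lambda)g_\lambda=0$ off the points, with $q_y(g_\lambda)=1$ and
with (\ref{bc}) at the other points. Put $m(\lambda)=r_y(g_\lambda)$ and
$F_\alpha=(\alpha-m)^{-1}$. Then $\Im m(\lambda)=\Im\lambda\,\|g_\lambda\|^2$,
and Krein's formula \cite{AGHH} reads
\begin{equation}\label{krein}
(H_\alpha-\lambda)^{-1}\phi=(H^y-\lambda)^{-1}\phi
+F_\alpha(\lambda)\Bigl(\int g_\lambda\phi\,dx\Bigr)g_\lambda .
\end{equation}
Let $\mathcal K_y$ be the closed span of the $g_\lambda$. We have
\[
F_\alpha(\lambda)g_\lambda=F_\alpha(i)(H_\alpha-i)(H_\alpha-\lambda)^{-1}g_i .
\]
So $\mathcal K_y$ is the cyclic subspace of $g_i$ for $H_\alpha$. Moreover,
the spectral measure of $g_i$ is equivalent to the measure $\mu_\alpha$ which
represents the Herglotz function $F_\alpha$. Since
$\int\Im F_\alpha(\lambda)\,d\alpha=\pi$ for $\Im\lambda>0$, the measure
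$\int\mu_\alpha\,d\alpha$ is the Lebesgue measure.

By Proposition \ref{proposition_exponential} and the Fubini theorem, almost
surely there is a set $\Sigma\subset\R$ of full measure, independent of
$\alpha$, with the following property. If $E\in\Sigma$, then $E$ is not an
eigenvalue of $H^y$, and
\[
g=v_y-(H^y-E-i0)^{-1}(-\Delta-E)v_y
\]
exists and decays exponentially. For almost every $\alpha$, the measure
$\mu_\alpha$ is concentrated on $\Sigma$.

Let $E\in\Sigma$ and $\lambda=E+i\zeta$. The imaginary part of $g$ belongs to
the kernel of $H^y-E$, so $g$ is real. Since $g-g_\lambda\in\mathcal D(H^y)$,
\[
g_\lambda=g+i\zeta(H^y-\lambda)^{-1}g\to g\qquad(\zeta\downarrow0).
\]
Hence $g\in\mathcal K_y$ and $m(E+i0)=r_y(g)\in\R$.

If $r_y(g)\neq\alpha$, then $\Im F_\alpha(E+i0)=0$, and the set of such
energies has $\mu_\alpha$-measure zero. If $r_y(g)=\alpha$, then $g$ is an
eigenfunction of $H_\alpha$. As $H_\alpha$ is cyclic on $\mathcal K_y$, we
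have proved that almost surely, for all $y\in Y$,
\begin{quote}
$(*)$\quad $\mathcal K_y$ is spanned by exponentially decaying eigenfunctions
of $H$ whose eigenvalues are not eigenvalues of $H^y$.
\end{quote}

Next let $\mathcal M$ be the orthogonal complement of all the $\mathcal K_y$,
$y\in Y$. It reduces $H$. For $\phi\in\mathcal M$, (\ref{krein}) shows that
$(H-\lambda)^{-1}\phi$ has zero charge on $Y$. By (\ref{bc}), it also vanishes
on $Y$. In particular it equals $(H'-\lambda)^{-1}\phi$.

It follows that $1_J(H')\phi=1_J(H)\phi$ for every bounded interval $J$. This
vector lies in $(H-i)^{-1}\mathcal M$, and hence vanishes on $Y$. By Lemma
\ref{lemma_uniqueness} (i), the real line is covered by countably many bounded
intervals $J$ with $\mathcal N(J)<\rho_1$. By Lemma \ref{lemma_uniqueness}
(ii), $1_J(H')\phi=0$ for all of them. Thus $\mathcal M=\{0\}$ almost surely.

Therefore the eigenfunctions in $(*)$ span $L^2(\R^2)$. In particular, each
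eigenvalue $E$ of $H$ occurs in $(*)$ for some $y$. If its multiplicity were
larger than one, some eigenfunction would have $q_y=0$. It would then be an
eigenfunction of $H^y$, contrary to $(*)$. So all eigenvalues are simple, and
all eigenfunctions decay exponentially. The eigenvalues are dense because
$\sigma(H)=\R$ by Theorem \ref{theorem_KMN}. \qed

\section{Appendix}
\subsection{Fractional moments of resolvents}
\begin{lemma}\label{lemma_weak}
Let $K_1$ and $K_2$ be Hilbert--Schmidt operators.
\begin{enumerate}
\item[(i)] Let $A$ be self-adjoint. Then $K_1(A-E-i0)^{-1}K_2$ exists as a
limit in the Hilbert--Schmidt norm for almost every $E$. For every bounded
interval $J$,
\[
\int_J\|K_1(A-E-i0)^{-1}K_2\|_\HS^{1/2}\,dE
\leq C_J\|K_1\|_\HS^{1/2}\|K_2\|_\HS^{1/2}.
\]
\item[(ii)] Let $B$ be a contraction on a finite dimensional space. Then, with
an absolute constant $C$,
\[
\int_{|z|=1}\|K_1(1-zB)^{-1}K_2\|_\HS^{1/2}\,|dz|
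\leq C\|K_1\|_\HS^{1/2}\|K_2\|_\HS^{1/2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By \cite[Lemma 3.1]{AENSS}, the limit exists almost everywhere, and its
Hilbert--Schmidt norm exceeds $t$ on a set of measure at most
$C\|K_1\|_\HS\|K_2\|_\HS/t$. The assertion follows by integration.

(ii) The matrix $(1-zB)^{-1}$ has nonnegative real part for $|z|<1$, and it
equals $1$ at $z=0$. Polarization and Kolmogorov's inequality for analytic
functions with nonnegative real part give
\[
\int_{|z|=1}|(u,(1-zB)^{-1}v)|^{1/2}\,|dz|\leq C\|u\|^{1/2}\|v\|^{1/2}.
\]
Take $u=K_1^*\xi$ and $v=K_2\xi'$, where $\xi,\xi'$ are independent standard
Gaussian vectors, and average. The mean of the right hand side is at most
$C\|K_1\|_\HS^{1/2}\|K_2\|_\HS^{1/2}$.

For any matrix $T$, the variable $(\xi,T\xi')$ has second moment $\|T\|_\HS^2$
and fourth moment at most $C\|T\|_\HS^4$. By the H\"older inequality,
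$\EE|(\xi,T\xi')|^{1/2}\geq c\|T\|_\HS^{1/2}$. This proves (ii).
\end{proof}

\end{document}
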